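\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prb}{\mathrm{Pr}}
\newcommand{\normal}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\muhat}{\widehat{\mu}}
\newcommand{\Shat}{\widehat{\Sigma}}
\newcommand{\Dhat}{\widehat{D}}
\newcommand{\Hhat}{\widehat{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}

\title{Robustly Learning a Gaussian: Optimal Error by Shrinking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

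\begin{abstract}
An adversary inspects samples from a $d$-dimensional Gaussian and adds an $\eps$-fraction of points of its own. Diakonikolas, Kamath, Kane, Li, Moitra and Stewart proved that the Gaussian can still be learned to total variation distance $O(\eps)$, with polynomially many samples and in time polynomial in $d$ and quasi-polynomial in $1/\eps$. We give a short proof of their theorem. It starts from the same coarse estimate as theirs, and replaces their filters, low-dimensional searches and stitching procedure by one potential argument.

The proof also gives more. The running time is polynomial in both $d$ and $1/\eps$, which answers a question they left open. When only the mean is unknown, the error is at most $0.7\eps$, slightly below their limiting bound of $\eps/\sqrt2$.
\end{abstract}

\section{Introduction}

\subsection{Background}

How well can a Gaussian be fitted to data when an $\eps$-fraction of the points come from somewhere else? The question goes back to Huber~\cite{Hub64}. On the real line, the median and the median absolute deviation give a Gaussian within total variation distance $O(\eps)$ of the true one, and this order is the best possible. In high dimensions there are depth-based estimators with optimal error~\cite{CGR18}, but no efficient way to compute them is known.

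Efficient estimators first appeared in~\cite{DKKLMS16,LRV16}. The algorithm of~\cite{DKKLMS16} has error $O(\eps\log^{3/2}(1/\eps))$, even against an adversary who may delete points as well as add them. Against such an adversary, no efficient statistical query algorithm has error $o(\eps\sqrt{\log(1/\eps)})$~\cite{DKS17}.

Diakonikolas, Kamath, Kane, Li, Moitra and Stewart~\cite{DKKLMS18} showed that the logarithm can be removed if the adversary only adds points, a setting they call the \emph{strong contamination model} (Definition~\ref{def:model}). From $n=\poly(d,1/\eps)$ samples, they learn $\normal(\mu,I)$ to error $(1/\sqrt2+O(1/\sqrt\beta+\eps^2))\eps$ in time $\poly(n,(1/\eps)^\beta)$, for any $\beta>0$. They learn an arbitrary Gaussian to error $O(\eps)$ in time $\poly(n,(1/\eps)^{O(\log^4(1/\eps))})$, and ask whether polynomial time is possible.

Their proof filters the data until only polylogarithmically many directions look suspicious, and searches those directions exhaustively. For the covariance it needs separate filters of degrees two and four, an interpolation argument for sums of chi-squared variables, and a rejection sampling scheme that stitches together estimates on two subspaces. The purpose of this paper is to prove the same results without these steps.

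\subsection{Our Results and Techniques}

Much of the difficulty in~\cite{DKKLMS18} comes from protecting the inliers: the filters may discard only an $O(\eps/\log(1/\eps))$-fraction of them, since discarding more could bias the estimate. We follow a different principle:
\begin{quote}
\emph{An estimator may distort the inliers heavily, provided that it can predict the distortion.}
\end{quote}

Consider first the problem of learning the mean. For a positive semidefinite matrix $A$ of trace $a$, we \emph{shrink} every point $x$ to
\[
\psi_A(x)=\frac{x}{1+x^TAx}\;.
\]
For any set $E$ of outliers, some choice of $A$ tames $E$ in all directions at once. Indeed, write $q=x^TAx$, and let $A$ minimize the average of $1/(1+q)$ over $E$. The gradient of this potential is $-M$, where $M=\E_E[\psi_A\psi_A^T]$. Moving from $A$ towards $avv^T$, for a unit vector $v$, cannot decrease the potential, so
\begin{equation}\label{eq:idea}
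a\,v^TMv\;\le\;\tr(AM)\;=\;\E_E\left[\frac{q}{(1+q)^2}\right]\;\le\;\frac14\;.
\end{equation}
The shrunken outliers therefore contribute at most $\eps/(2\sqrt a)$ to the empirical mean, whatever the dimension.

We do not know which points are outliers. But we can shrink simulated samples from a coarse estimate of the Gaussian, and subtract their moments from those of the shrunken data. The difference approximates $M$ well enough for us to decrease the potential until~\eqref{eq:idea} nearly holds. The same simulation tells us how to undo the effect of shrinking on the inliers. Taking $a=1/3$ gives our first result.

\begin{theorem}\label{thm:mean}
There is a universal constant $\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$ and $0<\tau<1$. Given an $\eps$-corrupted set of $n=\poly(d,1/\eps,\log(1/\tau))$ samples from $\normal(\mu,I)$, one can compute in time $\poly(n)$ a vector $\muhat$ such that, with probability at least $1-\tau$,
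\[
\dtv(\normal(\mu,I),\normal(\muhat,I))\le 0.7\,\eps<\eps/\sqrt2\;.
\]
\end{theorem}

To learn the covariance as well, we shrink the vector of linear and quadratic features of $x$ in the same way. Suppose that our current estimate has error $\delta\ge\eps$, and take $a=\eps/\delta$. The outliers contribute $O(\eps/\sqrt a)$. By Cauchy--Schwarz, the simulation mispredicts the effect of shrinking on the inliers by $O(\delta\sqrt a)$. Both terms are $O(\sqrt{\eps\delta})$, and iterating gives our main result.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that the following holds for $0<\eps,\tau<1$. Given an $\eps$-corrupted set of $n=\poly(d,1/\eps,\log(1/\tau))$ samples from $\normal(\mu,\Sigma)$, one can compute in time $\poly(n)$ a pair $\muhat,\Shat$ such that, with probability at least $1-\tau$,
\[
\dtv(\normal(\mu,\Sigma),\normal(\muhat,\Shat))\le C\eps\;.
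\]
If $\mu$ is known to be $0$, one may take $\muhat=0$.
\end{theorem}

Theorem~\ref{thm:mean} implies Theorem~1 of~\cite{DKKLMS18} for every $\beta$. Theorem~\ref{thm:main} implies their Theorem~2 and Corollary~1, with polynomial in place of quasi-polynomial time. The barrier described in~\cite[Section~6.6]{DKKLMS18} concerns filters that spare nearly every inlier, so it does not apply here.

We use no lemma of~\cite{DKKLMS18}. Like that paper, we begin with the estimate of~\cite{DKKLMS16}, and the task is to remove the logarithmic factor from its error. The other results we quote are the VC inequality, hypercontractivity, and the comparison between total variation and parameter distance for Gaussians.

\subsubsection*{More Related Work}

Several of our ingredients have precedents. The closest is~\cite[Section~5.2]{DKKLMS18}, which estimates the mean of a \emph{single} quadratic polynomial by clipping it and simulating the clipped part under the current estimate. We take from that paper the use of simulation, the plan of improving an estimate repeatedly, and the form of the regularity condition. A square-root recursion for the error also appears in~\cite{CDGW19}.

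Weights of the form $1/(1+x^TAx)$ are familiar from multivariate M-estimation~\cite{Mar76}, and correcting for downweighting by means of the model is classical~\cite{HRRS86,Win95}. Stopping when a top eigenvalue is small, and solving a convex problem that can only be observed approximately, are ideas from~\cite{DKKLMS16}; see~\cite{ORT26} for a recent treatment. Quadratic scores of bounded trace are used in~\cite{CDG19,DHL19}. Our update of $A$ is a Frank--Wolfe step~\cite{FW56,Haz08}. What we add is the use of~\eqref{eq:idea}, which makes the simulation idea work for all polynomials at once.

For the mean, Diakonikolas, Kane, Pensia and Pittas~\cite{DKPP23} obtain error $O(\eps)$ in Huber's model with $\widetilde O(d/\eps^2)$ samples and almost linear time. They retain the multi-directional filter and the exhaustive search. Our sample bounds are much larger and we have not optimized them: for constant $\tau$ they are $\widetilde O(d^6/\eps^2)$ in Theorem~\ref{thm:mean}, as in~\cite{DKKLMS18}, and $O(d^{12}/\eps^4)$ in Theorem~\ref{thm:main}. We know of no earlier polynomial-time algorithm with error $O(\eps)$ for unknown covariance.

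\subsection{Organization}

Section~\ref{sec:prelims} fixes notation and collects standard facts. Section~\ref{sec:shrink} gives the shrinking procedure. We apply it to the mean in Section~\ref{sec:mean}, and to the mean and covariance together in Section~\ref{sec:improve}. Section~\ref{sec:full} completes the proof of Theorem~\ref{thm:main}, which does not depend on Section~\ref{sec:mean}.

\section{Preliminaries}\label{sec:prelims}

We write $D=\normal(\mu,\Sigma)$ for the unknown Gaussian and $N=\normal(0,I)$ for the standard one. The symbols $\E_F$ and $\Prb_F$ refer to a random point of a distribution $F$, or to a uniform point of a finite multiset $F$. The norm $\|\cdot\|_2$ is Euclidean for vectors and spectral for matrices. Running times count operations on real numbers, with Gaussian sampling and eigendecomposition as polynomial-time primitives.

Throughout, $\rho\in(0,1/14]$ is a small universal constant. Its value matters only for the constant $0.7$ in Theorem~\ref{thm:mean}, and the constants hidden in our error bounds do not depend on it. We assume that $\eps\le\eps_0$, where $\eps_0\le\rho$ is a sufficiently small constant chosen after $\rho$. For larger $\eps$, Theorem~\ref{thm:main} is trivial once $C\ge1/\eps_0$.

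\subsection{The Contamination Model}

\begin{definition}[\cite{DKKLMS18}]\label{def:model}
An \emph{$\eps$-corrupted} set of $n$ samples from $D$ is a multiset $S=G\cup E$. Here $G$ consists of $(1-\eps)n$ independent samples from $D$, and $E$ consists of $\eps n$ points chosen by an adversary who has seen $G$. The algorithm receives $\eps$ and $S$, but not the partition.\footnote{In later literature, ``strong contamination'' usually allows deletions too. Here, as in~\cite{DKKLMS18}, it does not.}
\end{definition}

Our algorithms also draw a \emph{reference set} $R$ of $n$ independent samples from $N$. For a scalar-, vector- or matrix-valued function $f$, they can then compute
\begin{equation}\label{eq:Gamma}
\Gamma[f]\;:=\;\frac{\E_S[f]}{1-\eps}-\E_R[f]\;=\;\bar\eps\,\E_E[f]+\E_G[f]-\E_R[f]\;,
\qquad\text{where }\bar\eps=\frac{\eps}{1-\eps}\;.
\end{equation}

\subsection{Shrunken Features}

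A \emph{feature map of degree $k$} is a map $z:\R^d\to\R^m$ whose coordinates are polynomials of degree at most $k$. We will use $k=1$ and $k=2$. Given $z$ and a number $a\in(0,1]$, let $\cA$ be the convex set of symmetric $m\times m$ matrices $A$ with
\[
\tr A=a\qquad\text{and}\qquad A\succeq(\rho a/m)I\;.
\]
For $A\in\cA$, define the following functions of $x$, in which $z$ stands for $z(x)$:
\[
w_A=\frac1{1+z^TAz}\;,\qquad\psi_A=w_A\,z\;.
\]
A \emph{test function} is one of $\ip v{\psi_A}$, $\ip v{\psi_A}^2$ and $w_A\ip vz^2$, where $A\in\cA$ and $v$ is a unit vector.

\subsection{A Deterministic Regularity Condition}

We need only one property of the random sets $G$ and $R$.

\begin{definition}
A multiset $G$ is \emph{$(\eta,\ell)$-good} for a distribution $D$ if $|\Prb_G[p>0]-\Prb_D[p>0]|\le\eta$ for every polynomial $p$ of degree at most $\ell$.
\end{definition}

The sets $\{p>0\}$ form a class of VC dimension at most $\binom{d+\ell}{\ell}$, so the VC inequality gives the following.

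\begin{fact}[see {\cite[Chapters 2--4]{DL01}}]\label{fact:vc}
For constant $\ell$, a set of $O((d^\ell+\log(1/\tau))/\eta^2)$ or more independent samples from $D$ is $(\eta,\ell)$-good for $D$ with probability at least $1-\tau$.
\end{fact}

Goodness is preserved when the same invertible affine map is applied to $G$ and $D$, even if the map depends on the data. We can therefore change coordinates without taking fresh samples.

\begin{lemma}\label{lem:good}
If $G$ is $(\eta,4k)$-good for $D$ with $\eta\le\rho^2a\eps/(2m)$, then $|\E_G[f]-\E_D[f]|\le\rho\eps$ for every test function $f$.
\end{lemma}

\begin{proof}
Let $K=m/(\rho a)\ge1$. Since $w_A\le1$ and $w_A\|z\|_2^2\le K$, we have $|f|\le K$. Thus $\E[f]=-K+\int_{-K}^K\Prb[f>s]\,ds$ under any distribution. Moreover $f=p_1/p_2$ for polynomials of degree at most $4k$ with $p_2>0$, so $\{f>s\}=\{p_1-sp_2>0\}$. The two expectations therefore differ by at most $2K\eta\le\rho\eps$.
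\end{proof}

\subsection{Comparing Two Gaussians}

For $D=\normal(\mu,\Sigma)$ and $\Dhat=\normal(\muhat,\Shat)$ with $\Shat\succ0$, let
\[
\Delta(D,\Dhat)=\max\left\{\|\Shat^{-1/2}(\mu-\muhat)\|_2,\ \|\Shat^{-1/2}\Sigma\Shat^{-1/2}-I\|_F\right\}\;.
\]
Like $\dtv$, this quantity is unchanged when an invertible affine map is applied to both Gaussians.

\begin{lemma}\label{lem:compare}
If $\Delta(D,N)\le\delta\le1/2$, then $|\E_D[f]-\E_N[f]|\le3\delta\,\E_N[f^2]^{1/2}$ for every $f\in L^2(N)$. In particular, $\dtv(D,N)\le3\delta$.
\end{lemma}

\begin{proof}
Rotate so that $\Sigma$ is diagonal, with entries $1+s_i$, and let $L$ be the density of $D$ with respect to $N$. A Gaussian integral in each coordinate gives
\[
\E_N[L^2]=\prod_{i=1}^d\frac{\exp(\mu_i^2/(1-s_i))}{\sqrt{1-s_i^2}}
\le\exp\left(2\|\mu\|_2^2+\|\Sigma-I\|_F^2\right)\le1+9\delta^2\;.
\]
Hence $\E_N[(L-1)^2]\le9\delta^2$. Apply Cauchy--Schwarz to $\E_N[(L-1)f]$, and take $f$ to be an indicator for the last claim.
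\end{proof}

We use the converse only to restate the guarantee of the initial estimate.

\begin{fact}[{\cite[Theorem 1.8]{AAL23}}]\label{fact:tv}
If $D_1,D_2$ are nondegenerate Gaussians with $\dtv(D_1,D_2)<1/600$, then $\Delta(D_1,D_2)\le200\,\dtv(D_1,D_2)$.
\end{fact}

\subsection{The Initial Estimate}

\begin{fact}[{\cite[Theorem 1.2]{DKKLMS16}}]\label{fact:warm}
There is a polynomial-time algorithm that takes an $\eps$-corrupted set of $\widetilde O(d^2\log^5(1/\tau)/\eps^2)$ or more samples from a Gaussian $D$ and, with probability at least $1-\tau$, returns a Gaussian $\Dhat_0$ with $\dtv(D,\Dhat_0)=O(\eps\log^{3/2}(1/\eps))$.
\end{fact}

This is proved for an adversary who replaces samples, and such an adversary can simulate ours. Two Gaussians at total variation distance less than $1$ have the same affine support. After projecting the data onto the support of $\Dhat_0$, we may thus assume that $D$ and $\Dhat_0$ are nondegenerate.

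\section{Shrinking the Outliers}\label{sec:shrink}

We now turn~\eqref{eq:idea} into an algorithm. It estimates how much the mean of the shrunken features under $D$ differs from their mean under $N$.

\begin{theorem}\label{thm:shrink}
Let $z:\R^d\to\R^m$ be a feature map of degree $k$, let $a\in(0,1]$, and let $\xi\ge\rho$. Suppose that $G$ and $R$ are $(\eta,4k)$-good for $D$ and $N$ respectively, with $\eta\le\rho^2a\eps/(2m)$, and that
\begin{equation}\label{eq:hyp}
\left|\E_D[\ip v{\psi_A}^2]-\E_N[\ip v{\psi_A}^2]\right|\le\xi\eps
\qquad\text{for all $A\in\cA$ and all unit vectors $v$.}
\end{equation}
Then $\textsc{Shrink}(S,R,z,a,\xi)$ stops after at most $8m/\rho^3$ iterations, and returns $A\in\cA$ and $y\in\R^m$ with
\[
\left\|y-\left(\E_D[\psi_A]-\E_N[\psi_A]\right)\right\|_2\le\bar\eps\sqrt{\frac{1+4\rho}{4a}+6\xi}\;+\;2\rho\eps\;.
\]
\end{theorem}

The procedure is Algorithm~\ref{alg:shrink}. Whenever the shrunken outliers appear to have a large second moment in some direction, it moves a little of the trace of $A$ to that direction.

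\begin{algorithm}[htb]
\begin{algorithmic}[1]
\Function{Shrink}{$S,R,z,a,\xi$}
\State Let $\lambda=(1+4\rho)/(4a)$ and $t=\rho^2/m$, and set $A\gets(a/m)I$.
\While{$\Gamma[\psi_A\psi_A^T]/\bar\eps$ has a unit eigenvector $v$ with eigenvalue above $\lambda+3\xi$}
\State Let $B=(1-\rho)a\,vv^T+(\rho a/m)I$.
\State $A\gets(1-t)A+tB$
\EndWhile
\State \Return $A$ and $y=\Gamma[\psi_A]$
\EndFunction
\end{algorithmic}
\caption{Shrinking the outliers in all directions}
\label{alg:shrink}
\end{algorithm}

\begin{proof}
The initial matrix and each $B$ lie in $\cA$, so $A$ stays in $\cA$. By~\eqref{eq:Gamma} and Lemma~\ref{lem:good}, every test function $f$ satisfies
\begin{equation}\label{eq:decomp}
\left|\Gamma[f]-\bar\eps\,\E_E[f]-(\E_D[f]-\E_N[f])\right|\le2\rho\eps\;.
\end{equation}
Together with~\eqref{eq:hyp} and $\xi\ge\rho$, this gives
\begin{equation}\label{eq:oracle}
\left|\Gamma[\ip v{\psi_A}^2]/\bar\eps-\E_E[\ip v{\psi_A}^2]\right|\le3\xi
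\qquad\text{for all unit vectors $v$.}
\end{equation}

If the loop stops, then~\eqref{eq:oracle} shows that $\E_E[\ip v{\psi_A}^2]\le\lambda+6\xi$ for all unit $v$. By Jensen's inequality, $\|\E_E[\psi_A]\|_2\le\sqrt{\lambda+6\xi}$. The error bound follows from~\eqref{eq:decomp} with $f=\ip v{\psi_A}$.

To see that the loop stops, we follow the potential $\E_E[w_A]\in[0,1]$. Consider a step from $A$ to $A'$, and write $w=w_A$ and $w'=w_{A'}$. Since $t\le\rho$ and $tB\preceq taI\preceq\rho A$, we have $(1-\rho)A\preceq A'\preceq(1+\rho)A$. Hence $w/(1+\rho)\le w'\le w/(1-\rho)$. Also $w^2\,z^TAz\le1/4$, because $q/(1+q)^2\le1/4$ for $q\ge0$. So at every point,
\[
w-w'=t\,ww'\left(z^TBz-z^TAz\right)
\ge t\left(\frac{1-\rho}{1+\rho}\,a\ip v{\psi_A}^2-\frac1{4(1-\rho)}\right)\;.
\]
By~\eqref{eq:oracle}, the vector $v$ chosen in this step has $\E_E[\ip v{\psi_A}^2]\ge\lambda$. Averaging over $E$ and using $\rho\le1/14$,
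\[
\E_E[w]-\E_E[w']\ge\frac t4\left(\frac{(1-\rho)(1+4\rho)}{1+\rho}-\frac1{1-\rho}\right)
=\frac t4\cdot\frac{\rho-7\rho^2+4\rho^3}{1-\rho^2}\ge\frac{t\rho}8\;.
\]
There are therefore at most $8/(t\rho)=8m/\rho^3$ steps.
\end{proof}

This proof is where we need the adversary to be additive. With deletions, $\E_E$ would become an integral against a signed measure, and we could neither apply Jensen's inequality nor average a pointwise bound.

\section{Robustly Learning the Mean}\label{sec:mean}

When the covariance is known, one call to \textsc{Shrink} is enough.

\begin{theorem}\label{thm:onestep}
Let $D=\normal(\mu,I)$ with $\|\mu\|_2^2\le\rho\eps/2$. Suppose that $G$ and $R$ are $(\rho^2\eps/(6d),4)$-good for $D$ and $N$ respectively. Then from $S$ and $R$ one can compute in polynomial time a vector $\muhat$ with $\|\muhat-\mu\|_2\le(\sqrt3+O(\rho))\eps$.
\end{theorem}

The algorithm runs \textsc{Shrink} with $z(x)=x$, $a=1/3$ and $\xi=\rho$ to obtain $A$ and $y$. It then undoes the shrinking by returning
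\[
\muhat=\Hhat^{-1}y\;,\qquad\text{where }\Hhat=\E_R[w_A\,xx^T]\;.
\]

\begin{proof}
Write the density of $D$ with respect to $N$ as $e^{\ip\mu x-\|\mu\|_2^2/2}=1+\ip\mu x+r(x)$. Then $\E_N[r^2]=e^{\|\mu\|_2^2}-1-\|\mu\|_2^2\le\|\mu\|_2^4$. By Cauchy--Schwarz, every $f\in L^2(N)$ satisfies
\begin{equation}\label{eq:linear}
\left|\E_D[f]-\E_N[f]-\E_N[\ip\mu xf]\right|\le\frac{\rho\eps}2\,\E_N[f^2]^{1/2}\;.
\end{equation}
Let $A\in\cA$ and let $v$ be a unit vector. The function $f=\ip v{\psi_A}^2$ is even, so $\E_N[\ip\mu xf]=0$, and it has $\E_N[f^2]\le3$. Thus~\eqref{eq:linear} gives~\eqref{eq:hyp} with $\xi=\rho$. By Theorem~\ref{thm:shrink}, the output of \textsc{Shrink} satisfies
\[
\left\|y-(\E_D[\psi_A]-\E_N[\psi_A])\right\|_2\le\left(\sqrt3/2+O(\rho)\right)\eps\;.
\]
Let $H=\E_N[w_A\,xx^T]$. Taking $f=\ip v{\psi_A}$ in~\eqref{eq:linear} shows that $\E_D[\psi_A]-\E_N[\psi_A]$ is within $\rho\eps$ of $H\mu$. Lemma~\ref{lem:good} shows that $\|\Hhat-H\|_2\le\rho\eps$. Hence $\|y-\Hhat\mu\|_2\le(\sqrt3/2+O(\rho))\eps$.

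It remains to bound $\Hhat^{-1}$. For a unit vector $v$, the function $\ip vx^2$ is a probability density with respect to $N$. Jensen's inequality for this density gives
\[
v^THv=\E_N\left[\frac{\ip vx^2}{1+x^TAx}\right]
\ge\frac1{1+\E_N[\ip vx^2\,x^TAx]}
=\frac1{1+\tr A+2v^TAv}\ge\frac1{1+3a}=\frac12\;.
\]
So $\|\Hhat^{-1}\|_2\le2+O(\rho)$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Choose $n$ so that, with probability at least $1-\tau$, the algorithm of Fact~\ref{fact:warm} succeeds and $G$ and $R$ are good as required by Theorem~\ref{thm:onestep}. By Facts~\ref{fact:vc} and~\ref{fact:warm}, a polynomial $n$ suffices. Translate so that $\Dhat_0$ has mean zero. By Fact~\ref{fact:tv},
\[
\|\mu\|_2^2\le\Delta(\Dhat_0,D)^2=O(\eps^2\log^3(1/\eps))\;,
\]
which is at most $\rho\eps/2$ if $\eps_0$ is small enough. Theorem~\ref{thm:onestep} now gives $\muhat$ with
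\[
\dtv(\normal(\mu,I),\normal(\muhat,I))
=\Prb_{g\sim\normal(0,1)}\left[|g|\le\frac{\|\muhat-\mu\|_2}2\right]
\le\frac{\|\muhat-\mu\|_2}{\sqrt{2\pi}}
\le\left(\sqrt{\frac3{2\pi}}+O(\rho)\right)\eps\;.
\]
Since $\sqrt{3/(2\pi)}<0.692$, this is at most $0.7\eps$ for a small enough constant $\rho$.
\end{proof}

\section{Improving an Estimate of the Mean and Covariance}\label{sec:improve}

We next show how to improve an estimate of an arbitrary Gaussian. We work in coordinates in which the current estimate is $N$.

\begin{theorem}\label{thm:improve}
There are universal constants $\delta_0\in(0,1/2]$ and $C_1\ge1$ with the following property. Suppose that $\Delta(D,N)\le\delta$, where $\eps\le\delta\le\delta_0$, and that $G$ and $R$ are $(\rho^2\eps^2/(4d^2),8)$-good for $D$ and $N$ respectively. Then $\textsc{Improve}(S,R,\delta)$ runs in polynomial time and returns a nondegenerate Gaussian $\Dhat$ with
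\[
\Delta(D,\Dhat)\le C_1\sqrt{\eps\delta}\;.
\]
\end{theorem}

We use the feature map
\begin{equation}\label{eq:features}
z(x)=\left(x,\ \frac{xx^T-I}{\sqrt2}\right)\;.
\end{equation}
Its values are pairs of a vector and a symmetric matrix. With the Frobenius inner product on matrices, these pairs form a Euclidean space of dimension $m=d(d+3)/2\le2d^2$. For a unit vector $v=(u,U)$ in this space, $\ip vz=\ip ux+(x^TUx-\tr U)/\sqrt2$ has mean $0$ and variance $1$ under $N$. Hypercontractivity~\cite{OD14} states that $\E_N[p^4]\le9^k\,\E_N[p^2]^2$ for every polynomial $p$ of degree at most $k$, so
\begin{equation}\label{eq:fourth}
\E_N[\ip vz^4]\le81\;.
\end{equation}
The parameters of $D$ can be read off from $\E_D[z]$. Namely, $\E_D[z]=(\mu,T)$, where $\Sigma=I+\sqrt2\,T-\mu\mu^T$. Algorithm~\ref{alg:improve} substitutes the output of \textsc{Shrink} into this formula.

\begin{algorithm}[htb]
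\begin{algorithmic}[1]
\Function{Improve}{$S,R,\delta$}
\State Let $z$ be as in~\eqref{eq:features}, and let $a=\eps/\delta$ and $\xi=27\delta/\eps$.
\State Let $y=(\muhat,\widehat T)$ be the vector returned by $\textsc{Shrink}(S,R,z,a,\xi)$.
\State \Return $\Dhat=\normal(\muhat,\Shat)$, where $\Shat=I+\sqrt2\,\widehat T-\muhat\muhat^T$
\EndFunction
\end{algorithmic}
\caption{Reducing the error from $\delta$ to $O(\sqrt{\eps\delta})$}
\label{alg:improve}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:improve}]
Since $\eps\le a\le1$ and $m\le2d^2$, the sets $G$ and $R$ are good as required by Theorem~\ref{thm:shrink}. Since $|\ip v{\psi_A}|\le|\ip vz|$, Lemma~\ref{lem:compare} and~\eqref{eq:fourth} bound the left side of~\eqref{eq:hyp} by $27\delta=\xi\eps$. Theorem~\ref{thm:shrink} thus gives the running time, and a matrix $A\in\cA$ with
\begin{equation}\label{eq:outliers}
\left\|y-(\E_D[\psi_A]-\E_N[\psi_A])\right\|_2=O(\sqrt{\eps\delta})\;.
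\end{equation}

Next we show that shrinking has almost the same effect on $D$ as on $N$. Fix a unit vector $v$, and let $f=\ip v{z-\psi_A}=(1-w_A)\ip vz$. Write $A=\sum_ia_iv_iv_i^T$ with orthonormal $v_i$. We have $(1-w_A)^2\le1-w_A\le z^TAz$, so Cauchy--Schwarz and~\eqref{eq:fourth} give
\[
\E_N[f^2]\le\sum_ia_i\,\E_N\left[\ip{v_i}z^2\ip vz^2\right]\le81a\;.
\]
By Lemma~\ref{lem:compare}, $|\E_D[f]-\E_N[f]|\le27\delta\sqrt a=27\sqrt{\eps\delta}$. As $\E_N[z]=0$ and $v$ was arbitrary,
\begin{equation}\label{eq:inliers}
\left\|\E_D[z]-(\E_D[\psi_A]-\E_N[\psi_A])\right\|_2\le27\sqrt{\eps\delta}\;.
\end{equation}

By~\eqref{eq:outliers} and~\eqref{eq:inliers}, both $\|\muhat-\mu\|_2$ and $\|\widehat T-T\|_F$ are $O(\sqrt{\eps\delta})$. In particular $\|\mu\|_2$ and $\|\muhat\|_2$ are $O(\delta)$, and
\[
\|\Shat-\Sigma\|_F\le\sqrt2\,\|\widehat T-T\|_F+(\|\mu\|_2+\|\muhat\|_2)\|\muhat-\mu\|_2=O(\sqrt{\eps\delta})\;.
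\]
Hence $\|\Shat-I\|_F=O(\delta)$, and $\Shat\succeq I/2$ if $\delta_0$ is small enough. It follows that
\[
\Delta(D,\Dhat)\le2\max\left\{\|\muhat-\mu\|_2,\ \|\Shat-\Sigma\|_F\right\}=O(\sqrt{\eps\delta})\;.\qedhere
\]
\end{proof}

\section{The General Algorithm}\label{sec:full}

The full algorithm computes the initial estimate and calls \textsc{Improve} $O(\log\log(1/\eps))$ times.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $n$ so that, with probability at least $1-\tau$, the algorithm of Fact~\ref{fact:warm} succeeds and $G$ and $R$ are good as required by Theorem~\ref{thm:improve}. By Facts~\ref{fact:vc} and~\ref{fact:warm}, a polynomial $n$ suffices. The rest of the argument is deterministic. If $\eps_0$ is small enough, then $C_1^2\eps\le\delta_0$, and Fact~\ref{fact:tv} gives $\Delta(D,\Dhat_0)\le\delta_0$.

Define $\delta_{j+1}=C_1\sqrt{\eps\delta_j}$. The ratio $\delta_j/(C_1^2\eps)$ starts in $[1,1/\eps]$ and is replaced by its square root at each step. So $\eps\le\delta_j\le\delta_0$ for all $j$, and $\delta_J\le2C_1^2\eps$ for $J=\lceil\log_2\log_2(1/\eps)\rceil$.

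Suppose that we have $\Dhat_j$ with $\Delta(D,\Dhat_j)\le\delta_j$. Apply to $S$ an affine map that takes $\Dhat_j$ to $N$. Run \textsc{Improve} on the result, with the same reference set $R$ and with $\delta=\delta_j$, and map its output back to obtain $\Dhat_{j+1}$. Goodness and $\Delta$ are affine invariant, so Theorem~\ref{thm:improve} gives $\Delta(D,\Dhat_{j+1})\le\delta_{j+1}$.

We return $\Dhat_J$. The total running time is polynomial, and Lemma~\ref{lem:compare} and affine invariance give
\[
\dtv(D,\Dhat_J)\le3\delta_J\le6C_1^2\,\eps\;.
\]
If $\mu=0$, then replacing the mean of $\Dhat_J$ by $0$ does not increase $\Delta(D,\Dhat_J)$, so the same bound holds.
\end{proof}

\end{document}
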